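\documentclass[11pt]{amsart}
\usepackage[top=3cm,left=3cm,right=3cm,bottom=3cm]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assm}[thm]{Assumption}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dis}{dis}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sV}{\mathscr{V}}

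\begin{document}
\title{On Hilbert schemes of curves of positive genus on cubic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any smooth complex cubic threefold. We prove that every
component of the Hilbert scheme of smooth curves of genus $g\geq1$ and
degree $e\geq10^9g$ on $X$ is generically smooth of dimension $2e$ and
is of general type. Thus, in every positive genus, the Abel--Jacobi map
fails to be the maximal rationally connected fibration once the degree
is large. The proof needs no description of the singularities of the
Hilbert scheme. Their effect on the canonical class is bounded by
relative Bogomolov inequalities for two vector bundles on $X$.
\end{abstract}

\maketitle

\section{Introduction}
Let $X\subset\PP^4$ be a smooth cubic threefold over $\C$, and let
$\calH^{e,g}(X)$ be the Hilbert scheme of smooth connected curves of
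degree $e$ and genus $g$ on $X$. Each of its components has an
Abel--Jacobi map to the intermediate jacobian $J(X)$. In small degree
this map explains the birational geometry of the Hilbert scheme.
Harris, Roth and Starr \cite{hrs1,hrs2} showed that for $e\leq5$ it is
the maximal rationally connected (MRC) fibration; see \cite{mt,im} for
elliptic quintics and rational quartics. Voisin \cite{voisin} proved the
same for elliptic sextics on a general $X$. These results raise the
question whether the Abel--Jacobi map still has rationally connected
fibers in large degree. We refer to \cite{voisin} for the bearing of
such fibers on the integral Hodge conjecture. Our main theorem gives a
negative answer in every positive genus.

\begin{thm}\label{intro main}
Let $X$ be a smooth complex cubic threefold, let $g\geq1$ and let
$e\geq10^9g$. Then $\calH^{e,g}(X)$ is not empty. Each of its
irreducible components is generically smooth of dimension $2e$,
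dominates the moduli space of curves of genus $g$, and is of general
type.
\end{thm}

\begin{cor}\label{intro cor}
Let $X$, $g$ and $e$ be as above.\\
(a) On every component of $\calH^{e,g}(X)$, the components of a general
fiber of the Abel--Jacobi map have positive dimension and are of general
type. In particular this map is not the MRC fibration.\\
(b) If $C$ is a general curve of genus $g\geq2$, then every component of
the space of embeddings $C\hookrightarrow X$ of degree $e$ has dimension
$2e-3g+3$ and is of general type.
\end{cor}

\begin{rmk}
We have not tried to optimize the constant $10^9$. The bound is linear
in $g$ and does not depend on $X$. The assumption $g\geq1$ enters
through the minimal model of a family of curves.
\end{rmk}

The closest earlier results of this kind concern rational curves on
hypersurfaces of higher dimension. Starr \cite{starr} computed the
canonical class of the Kontsevich space of a general hypersurface of
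degree $d$ in $\PP^n$. He proved general type in a range where $e+d\leq
n$, by showing that the singularities are canonical. Non-uniruledness
was proved by de Jong and Starr \cite{djs} for odd $e\geq5$ on a general
cubic fourfold, and by Beheshti \cite{beheshti} for $(n+1)/2\leq d\leq
n-3$.

We outline the proof. Let $B$ be a smooth projective model of a
component. Let $h$ be the divisor of curves meeting a plane, which is
big, and let $\delta_1$ be the divisor along which a line splits off.
The terms of the canonical class that need attention are
$$
2h-\delta_1-\Lambda .
$$
Here $\Lambda$ is the divisor of the torsion sheaf $R^1\pi_*f^*T_X$,
where $\pi$ is the family of curves and $f$ is its map to $X$. It
accounts for the unknown singularities of the moduli space. Along
$\Lambda$ and $\delta_1$, the bundle $f^*T_X$ is unstable on the fibers
and can be modified so that its discriminant drops. The same happens to
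$f^*\Omega^1_{\PP^4}$ along $\delta_1$. The total drop is limited by a
Bogomolov inequality. In the simplest situation, and up to small errors,
this gives
$$
\tfrac43\delta_1+\tfrac53\Lambda\preceq\tfrac83h,\qquad
\tfrac38\delta_1\preceq\tfrac58h .
$$
Adding these and multiplying by $3/5$, we get
$\delta_1+\Lambda\preceq\frac{79}{40}h$, which is just enough. To apply
the Bogomolov inequality on every component we need the following.

\begin{prop}
If $g\geq1$ and $e>108g$, then on a general curve of any component of
$\calH^{e,g}(X)$, consecutive Harder--Narasimhan slopes of $T_X$ differ
by at most $8g+2$. The same holds for $\Omega^1_{\PP^4}$.
\end{prop}

Several known ideas are used. The computation of the canonical class by
Riemann--Roch follows \cite{starr}. Global generation of a twist of
$T_X$ was used to control normal sheaves in \cite{bs,beheshti}. Our
Bogomolov inequality is an approximate version of Moriwaki's
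\cite{moriwaki}, and modifications along fibers go back to Langton
\cite{langton}. The proposition above is proved by the Grauert--M\"ulich
method, as developed for families of curves in \cite{prt,lrt}, together
with the use of adjoint divisors from \cite{lt}.

The paper is organized as follows. Section 2 studies a general curve of
a component. Section 3 introduces the divisor classes on $B$ and proves
some inequalities among them. In section 4 we bound the canonical class
from below. Section 5 contains the Bogomolov inequality and the
modifications to which it is applied. The main theorem is proved in
section 6.\\

\textbf{Notations and conventions:}\\
1. We work over $\C$. Always $g\geq1$, and $\gamma=g/e$;\\
2. $H$ is the hyperplane class of $X$, or its pull back to a variety
mapping to $X$;\\
3. $T=T_X$ and $W=\Omega^1_{\PP^4}(1)|_X=\ker(\calO_X^5\to\calO_X(1))$.
Their slopes are $\mu(T)=2/3$ and $\mu(W)=-1/4$. We have
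$\ch_2(T)=-2H^2$ and $\ch_2(W)=-H^2/2$;\\
4. The bundles $T(1)=\Omega_X^2(3)$, $T^\vee(2)$, $W(1)$ and $W^\vee$
are globally generated;\\
5. $A\preceq A'$ means that the numerical class $A'-A$ is
pseudo-effective;\\
6. The first Chern class of a coherent sheaf includes the contribution
of its torsion.

\section{Restriction of bundles to a general curve}
In this section $\calH$ is a component of $\calH^{e,g}(X)$ with its
reduced structure, which we replace by a smooth dense open subset
whenever convenient. Let $\mathscr{C}\to\calH$ be the universal curve,
$C$ a general fiber, and $N$ the normal bundle of $C$ in $X$.
Deformation theory gives
$$
\dim\calH\geq\chi(N)=2e .
$$
Let $F(X)$ be the Fano surface of lines and $P\to F(X)$ the universal
line. The canonical class of $F(X)$ is the Pl\"ucker class, and $F(X)$
contains no rational curve \cite{cg}. By the Lefschetz theorem, $X$ is
simply connected and every surface in $X$ has degree at least $3$.

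\subsection{The evaluation map}
The first lemma is a case of adjunction theory; compare
\cite{fujita,lt}.

\begin{lem}\label{adjunction}
Let $Y$ be a smooth projective variety of dimension $2$ or $3$, and let
$\varphi:Y\to X$ be generically finite onto its image. If
$K_Y+\frac74H$ is not pseudo-effective, then either $\varphi$ is
birational onto $X$, or it factors through a rational map
$Y\dashrightarrow P$.
\end{lem}

\begin{proof}
Run the minimal model program for $Y$ over $X$ \cite{km}. It ends with a
terminal variety $\varphi_1:Y_1\to X$ whose canonical class is
$\varphi_1$-nef. The class $K_{Y_1}+\frac74H$ is not nef, for otherwise
$K_Y+\frac74H$ would be pseudo-effective. So there is an extremal
contraction $\psi:Y_1\to Z$ on whose fibers $H$ is ample and
$-K_{Y_1}\equiv\tau H$, with $\tau>7/4$.

If the general fiber of $\psi$ is a curve $\Gamma$, then
$\tau H\cdot\Gamma=2$. Hence $\Gamma$ maps isomorphically to a line, and
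we get a map to $P$. If the general fiber is a surface, it is a smooth
del Pezzo surface of degree at least $3\tau^2>9$, which is impossible.

Suppose that $\psi$ is birational. If its fibers have dimension at most
one, then some contracted curve has $-K_{Y_1}\cdot\Gamma\leq1$; for
small contractions see \cite[(2.3.2)]{mori}. This contradicts $\tau>1$.
Otherwise $\psi$ contracts a surface to a point. A general $S\in|H|$ is
smooth and meets this surface in an irreducible curve $\Gamma$ with
$H\cdot\Gamma\geq3$. On $S$ we have $\Gamma^2<0$ and
$K_S\cdot\Gamma=(1-\tau)H\cdot\Gamma<-1$, which is impossible.

It remains to consider the case where $\dim Y=3$ and $Z$ is a point.
Then $\varphi_1$ is finite and its ramification divisor has class
$(2-\tau)H$, so $\tau\leq2$. A general $S\in|H|$ is a smooth del Pezzo
surface with $-K_S\equiv(\tau-1)H$. It contains a curve of anticanonical
degree at most $3$. Thus $\tau-1$ is a fraction in $(3/4,1]$ with
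numerator at most $3$, and $\tau=2$. By purity $\varphi_1$ is \'etale,
hence an isomorphism.
\end{proof}

\begin{lem}\label{no lift}
If $e>8g$, then $\mathscr{C}\to X$ does not factor rationally through
$P$.
\end{lem}

\begin{proof}
Suppose it does. Then $C$ lifts to $P$, and its image in $F(X)$ is a
curve. Let $\Gamma$ be the normalization of this curve, $g'$ its genus
and $d=K_{F(X)}\cdot\Gamma\geq1$. We have $1\leq g'\leq g$. At a general
point, the tangent space to the family of these curves injects into the
sections of the normal sheaf of $\Gamma\to F(X)$ modulo torsion
\cite[Section 3.B]{hm}. This line bundle has degree at most $2g'-2-d$,
so the family has dimension at most $g-1$.

Now fix $\Gamma$. The curve $C$ is a smooth $k$-section, for some
$k\geq1$, of the ruled surface $P_\Gamma$, on which $H^2=d$. On this
surface
$$
C^2=k(2e-kd),\qquad 2g-2=(k-1)(2e-kd)+k(2g'-2).
$$
If $k\geq2$, then $C^2\leq4g-4$ and $h^0(\calO_C(C))\leq4g$. If $k=1$,
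then $h^0(\calO_C(C))\leq\max(g,2e-g)$. Altogether
$\dim\calH\leq\max(5g,2e-1)<2e$, a contradiction.
\end{proof}

\begin{prop}\label{evaluation}
Assume that $e>8g$.\\
(a) The map $\mathscr{C}\to X$ is dominant with irreducible general
fiber.\\
(b) We have $h^0(N)\leq2e+2g$.\\
(c) If $X'\to X$ is a birational morphism from a smooth projective
variety, then the strict transform of a general $C$ satisfies
$K_{X'/X}\cdot C\leq2g$.
\end{prop}

\begin{proof}
Let $Y$ be smooth projective and generically finite over its image in
$X$, and suppose that $\mathscr{C}\to X$ factors through a dominant
rational map to $Y$. Then $n=\dim Y$ is $2$ or $3$, and a general $C$
embeds in $Y$. Its normal bundle is generically generated by sections,
so it contains $\calO_C^{n-1}$ with torsion quotient. Hence
$h^1(N_{C/Y})\leq(n-1)g$, and Riemann--Roch gives
\begin{equation}\label{dimension bound}
2e\leq\dim\calH\leq h^0(N_{C/Y})\leq-K_Y\cdot C+2g .
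\end{equation}
It follows that $(K_Y+\frac74H)\cdot C\leq2g-e/4<0$. The curves $C$
sweep out $Y$, so Lemmas \ref{adjunction} and \ref{no lift} show that
$Y\to X$ is birational. Take for $Y$ a model of the algebraic closure in
$\C(\mathscr{C})$ of the function field of the image. This gives (a).
Parts (b) and (c) are \eqref{dimension bound} for $Y=X$ and $Y=X'$.
\end{proof}

\subsection{Slopes}
Let $V=T_{[C]}\calH\subset\mathrm{H}^0(N)$. The relative tangent sheaf
of $\mathscr{C}\to X$ restricts on $C$ to
$\sK=\ker(V\otimes\calO_C\to N)$.

\begin{lem}\label{kernel}
If $e>8g$, then $\mu_{\min}(\sK)\geq-8g-2$.
\end{lem}

\begin{proof}
Let $N_1\subset N$ be the part of the Harder--Narasimhan filtration with
slopes at least $2g$. Let $\sK_0$, $\sK_1$ and $\sK_2$ be the kernels of
the evaluation maps on all sections of $N$, $N_1$ and $N/N_1$. Since
$N_1$ is globally generated and $\mathrm{H}^1(N_1)=0$, the bundle
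$\sK_0$ is an extension of $\sK_2$ by $\sK_1$. By Butler's theorem
\cite[Corollary 1.3]{butler}, the condition $\mu_{\min}(N_1)\geq2g$
implies $\mu_{\min}(\sK_1)\geq-2$. The bundle $\sK_2$ has degree at
least $-4g$ and lies in a trivial bundle, so all its quotients have
degree at least $-4g$. Thus a coherent quotient of $\sK_0$ of rank $r$
has degree at least $-2r-4g$.

By Proposition \ref{evaluation}(b), $\sK_0/\sK$ lies in a trivial bundle
of rank at most $2g$. So a quotient $\sK/\sK'$ of rank $r\geq1$
satisfies
$$
\deg(\sK/\sK')\geq\deg(\sK_0/\sK')\geq-2(r+2g)-4g\geq-(8g+2)r.\qedhere
$$
\end{proof}

\begin{prop}\label{slopes}
Assume that $e>108g$, and let $\sE$ be $T$ or $W$. Then consecutive
Harder--Narasimhan slopes of $\sE|_C$ differ by at most $8g+2$. In
particular
$$
\mu_{\max}(\sE|_C)-\mu_{\min}(\sE|_C)\leq30g,\qquad
\mathrm{H}^1(C,T|_C)=0 .
$$
\end{prop}

\begin{proof}
Suppose that there is a larger gap after a term $\sE'_C$ of rank $p$.
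These subbundles define a map from $\mathscr{C}$ to the Grassmann bundle
of $\sE$. Its derivative along the fibers of $\mathscr{C}\to X$
restricts on $C$ to a homomorphism
$\sK\to\mathscr{H}om(\sE'_C,\sE|_C/\sE'_C)$. This vanishes by Lemma
\ref{kernel}. By Proposition \ref{evaluation}(a), there is a saturated
subsheaf $\sE'\subset\sE$ on $X$ that agrees with $\sE'_C$ at a general
point of $C$.

Write $\det\sE'=\calO_X(a)$. If $\sE=T$, then $a\leq p-1$, because $T$
and $\bigwedge^2T\otimes\calO_X(-2)=\Omega^1_X$ have no sections. If
$\sE=W$, then $a\leq-1$. Indeed, a saturated subsheaf of $\calO_X^5$
with $a\geq0$ is trivial, while $\mathrm{H}^0(W)=0$.

The bundle $\bigwedge^p\sE$ is a subbundle of a sum of copies of
$\calO_X(a_0)$, where $a_0=2p$ for $T$ and $a_0=0$ for $W$. So the
inclusion of $\det\sE'$ is given by forms of degree $s=a_0-a$ with no
common divisor on $X$. Take a log resolution $X'\to X$ of the ideal they
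generate, and let $Z$ be the exceptional divisor defined by this ideal.
Then $\deg\sE'_C=ae+Z\cdot C$.

A divisor in $|sH|$ has multiplicity at most $3s$ at every point, so its
log canonical threshold is at least $1/(3s)$
\cite[Proposition 9.5.13]{laz}. An exceptional prime divisor of
discrepancy $k\geq1$ therefore has coefficient at most $3s(k+1)\leq6sk$
in $Z$. Proposition \ref{evaluation}(c) now gives
$$
\deg\sE'_C\leq ae+12g(a_0-a).
$$
The right side increases with $a$. For $T$ it is at most $24g$ if $p=1$
and at most $e+36g$ if $p=2$. For $W$ it is at most $-e+12g$. In each
case this is less than $p\,\mu(\sE)e$. But $\sE'_C$ destabilizes
$\sE|_C$, a contradiction.

The last two assertions follow, as $\mu_{\min}(T|_C)\geq2e/3-30g>2g-2$.
\end{proof}

\begin{lem}\label{nonempty}
If $e\geq9g+3$, then $\calH^{e,g}(X)$ is not empty.
\end{lem}

\begin{proof}
Write $e=3k+j$ with $0\leq j\leq2$, so that $k\geq3g+1$. Take a twisted
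cubic on a smooth hyperplane section through a general point of $X$. The
restriction of $T$ to it has a filtration with quotients $\calO(2)$,
$\calO(1)$, $\calO(3)$, and so it is ample. Take a cover of this curve
of degree $k$ and genus $g$, and attach $j$ free lines at general
points. We get a map $f$ from a nodal curve to $X$.

If $L$ has degree $g+2$ on the main component and $0$ on the lines, then
$f^*T$ and $f^*T\otimes L^{-1}$ have no $\mathrm{H}^1$. So $f$ deforms
to a map from a smooth curve with the same vanishing. On that curve
$L(-x-y)$ is effective for all points $x,y$, and hence
$\mathrm{H}^1(f^*T(-x-y))=0$. A general deformation of such a map to a
threefold is an embedding \cite[II.1.8]{kollar}.
\end{proof}

\section{Divisor classes on a family of curves}
The following assumption is in force in sections 3, 4 and 5.

\begin{assm}
We have $e>108g$, and $B$ is a smooth projective variety birational to a
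component of $\calH^{e,g}(X)$.
\end{assm}

By Proposition \ref{slopes} this component is generically smooth. We
work over an open set $B^\circ\subset B$ whose complement has
codimension at least $2$. We remove further subsets of codimension $2$
without comment, since this does not affect divisor classes.

Glue the universal curve to its minimal regular models over the generic
points of the boundary divisors. This gives a flat proper morphism
$\pi_0:U_0\to B^\circ$ with $U_0$ smooth. Resolve the rational map
$U_0\dashrightarrow X$ by successively blowing up its base points in the
fibers over these generic points. We obtain
$$
\rho:U\to U_0,\qquad \pi=\pi_0\rho:U\to B^\circ,\qquad f:U\to X,
$$
with $U$ smooth. Put $K=K_{U/B}$. We write $K_0$ for $K_{U_0/B}$ and for
its pull back to $U$. It is nef on the fibers.

Let $D\subset B$ be a prime divisor and $R=\calO_{B,D}$, with
uniformizer $t$. Then $U_R$ is a regular surface; let $F$ be its closed
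fiber. Lengths and intersection numbers on $U_R$ are taken over $R$, and
may be computed after strict henselization. There $\rho$ is a composite
of $\delta_D$ blow-ups of rational points. Let $E_j$ be the total
transforms of the exceptional curves. Then
$$
E_i\cdot E_j=-\delta_{ij},\qquad K=K_0+\sum E_j .
$$
Put $k_j=H\cdot E_j$ and $\beta_D=\sum k_j$. The $k_j$ are the
multiplicities of the base points. They satisfy $1\leq k_j\leq e$, and
they do not increase when one passes to an infinitely near point.

On $B$ we define
$$
h=\pi_*(H^2),\quad b=\pi_*(H\cdot K_0),\quad \beta=\sum\beta_DD,\quad
\kappa=\pi_*(K_0^2),\quad \lambda=c_1(\pi_*\calO(K)).
$$
Thus $\pi_*(H\cdot K)=b+\beta$. The class $h$ is big, because a curve is
determined by its Chow form. The sheaf $R^1\pi_*\calO(K)$ is torsion
free \cite{kollar2}, hence trivial, and so $c_1(R\pi_*\calO_U)=\lambda$.
For a vector bundle $\sG$ on $U$, Grothendieck--Riemann--Roch reads
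\begin{equation}\label{grr}
c_1(R\pi_*\sG)=\pi_*\bigl(\ch_2(\sG)-\tfrac12c_1(\sG)\cdot K\bigr)
+\rk(\sG)\lambda .
\end{equation}
The dual of $R^1\pi_*\sG$ is $\pi_*(\sG^\vee(K))$, and therefore
\begin{equation}\label{duality}
c_1(R\pi_*\sG)\preceq c_1(\pi_*\sG)+c_1\bigl(\pi_*(\sG^\vee(K))\bigr).
\end{equation}

\begin{lem}\label{norm}
Let $L$ be a line bundle on $U$, let $\sG\subset L^{\oplus n}$ be a
coherent subsheaf, and let $p=\rk\pi_*\sG$. Then
$$
c_1(\pi_*\sG)\preceq\frac pe\,\pi_*(L\cdot H).
$$
\end{lem}

\begin{proof}
We may assume that $p>0$ and that $\pi_*\sG$ is locally free. Let
$s_1,\dots,s_p$ be a basis of the sections of $\sG$ on a general fiber
$C$. Choose constant projections $l_i:L^{\oplus n}\to L$ such that
$\det(l_is_j(x_i))$ is not identically zero for $(x_1,\dots,x_p)\in
C^p$. Let $Z_1,\dots,Z_p\subset U$ be the preimages of general
hyperplanes. Then the determinant does not vanish at any point of
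$\prod(Z_i\cap C)$.

Each $Z_i$ is irreducible by Bertini's theorem, so it is finite and flat
of degree $e$ over $B^\circ$. On the fiber product of the $Z_i$, the
determinant is a section of
$(\det\pi_*\sG)^{-1}\otimes(L\boxtimes\dots\boxtimes L)$. Its norm is a
nonzero section of a line bundle of class
$pe^{p-1}\pi_*(L\cdot H)-e^pc_1(\pi_*\sG)$.
\end{proof}

\begin{cor}\label{hodge}
If a real divisor $L$ on $U$ has degree $0$ on a general fiber, then
$\pi_*(L^2)\preceq0$.
\end{cor}

\begin{proof}
We may assume that $L$ is integral. Apply \eqref{grr}, \eqref{duality}
and Lemma \ref{norm} to $\calO(nL)$. The two direct images in
\eqref{duality} have ranks at most $1$ and $g$. Divide by $n^2$ and let
$n\to\infty$.
\end{proof}

Let $\Delta_0$ be the reduced divisor over which $\pi_0$ has singular
fibers. For each $D$, let $Z_D$ be the fiber of $\pi_0$ minus its
reduction. Noether's formula gives the numerical equivalence
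\begin{equation}\label{noether}
12\lambda-\kappa\equiv\nu:=\sum\nu_DD,\qquad
\nu_D=Z_D\cdot(K_0-Z_D)+z_D .
\end{equation}
Here $z_D\geq0$ is the number of zeros of $dt$, viewed as a section of
$\Omega^1(-Z_D)$ on the surface over a general curve transversal to $D$.
It suffices to check \eqref{noether} over general complete intersection
curves in $B$, where it is the usual computation of $c_2$ of a fibered
surface. Since $Z_D^2\leq0$, we have $\nu_D\geq K_0\cdot Z_D\geq0$. If
$\nu_D=0$, then the reduced fiber is smooth, and either $Z_D=0$ or
$g=1$.

\begin{lem}\label{small classes}
We have
$$
0\preceq\lambda\preceq\gamma b,\qquad 0\preceq\kappa+\lambda,\qquad
\nu\preceq13\gamma b,\qquad\Delta_0\preceq15\gamma b .
$$
In particular $b$ is pseudo-effective.
\end{lem}

\begin{proof}
The sheaves $\pi_*\calO(mK)$, $m\geq1$, are weakly positive
\cite{viehweg}, so their determinants are pseudo-effective. Thus
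$\lambda\succeq0$. Lemma \ref{norm} for $L=\calO(K_0)$ gives
$\lambda\preceq\gamma b$.

If $g\geq2$, then $R^1\pi_*\calO(2K_0)=0$ by Kawamata--Viehweg
vanishing, and $\kappa+\lambda=c_1(\pi_*\calO(2K))\succeq0$. If $g=1$,
the canonical bundle formula gives
$$
K_0\sim_\Q\pi^*\Bigl(\lambda+\sum(1-1/n_D)D\Bigr),
$$
where $n_D$ is the multiplicity of the fiber; so $\kappa=0$. In both
cases $\nu\preceq13\lambda$ by \eqref{noether}.

If $g\geq2$, then $\Delta_0\leq\nu$. If $g=1$, we must add the divisors
with $n_D\geq2$. Their sum is $\preceq2b/e$ by the displayed formula.
\end{proof}

\section{The canonical class}
The sheaf $R^1\pi_*f^*T$ is torsion by Proposition \ref{slopes}. Let
$\ell_D$ be its length at $D$, and put $\Lambda=\sum\ell_DD$. In the
next statement it matters that $\delta_D$ has coefficient $1$. We obtain
this by using logarithmic vector fields.

\begin{prop}\label{canonical}
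We have
$$
K_B\succeq2h+b+\beta-\Lambda-\sum_{\delta_D>0}(\delta_D+1)D-38\gamma b .
$$
\end{prop}

\begin{proof}
Let $\Delta$ be the union of $\Delta_0$ and the divisors with
$\delta_D>0$. Put $\sV=\pi_0^*T_B(-\log\Delta)$. Let $\sT\subset
T_{U_0}$ be the sheaf of vector fields $\theta$ with $\theta(t)\in(t)$,
where $t$ is a local equation of $\Delta$. The natural map $\sT\to\sV$
is surjective away from the singular points of the reduced fibers.

\textit{Step 1: lifting vector fields.} Let $\sT'\subset\sT$ consist of
the fields that lift to $U$. We claim that $\sT/\sT'$ has length at most
$\delta_D$ over $D$. Consider one of the points that we blow up, with
maximal ideal $\mathfrak m$. A derivation lifts if it preserves
$\mathfrak m$, that is, if the linear form it induces on $\mathfrak
m/\mathfrak m^2$ is zero. If it preserves $(t)$, then the derivative of
the initial form of $t$ along this linear form vanishes. In
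characteristic zero, the two partial derivatives of a binary form of
positive degree cannot both vanish. So these linear forms span a space
of dimension at most one. The lifted derivations again preserve $(t)$,
and the claim follows by induction.

\textit{Step 2: the normal sheaf.} Using $d\pi_0$ and $df$, define $\sN$
on $U_0$ by
$$
0\longrightarrow\sT'\longrightarrow\sV\oplus\rho_*f^*T\longrightarrow
\sN\longrightarrow0 .
$$
On a general fiber $\sN$ is the normal bundle. The induced map
$T_B(-\log\Delta)\to\pi_{0*}\sN$ is, up to sign, the Kodaira--Spencer
map of the Hilbert scheme. So it is generically an isomorphism, and
$$
-K_B-\Delta\preceq c_1(\pi_{0*}\sN).
$$
The cokernel of $\rho_*f^*T\to\sN$ has support finite over $B^\circ$.
Hence $R^1\pi_{0*}\sN$ is a quotient of the torsion sheaf
$R^1\pi_{0*}(\rho_*f^*T)$. Put
$\xi=c_1(R\pi_{0*}\sT)-c_1(R\pi_{0*}\sV)$. The exact sequence and Step 1
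now give
\begin{equation}\label{first bound}
K_B+\Delta\succeq-c_1(\pi_*f^*T)+\xi-\sum\delta_DD .
\end{equation}

\textit{Step 3: Riemann--Roch.} By \eqref{grr},
$$
-c_1(\pi_*f^*T)=2h+b+\beta-3\lambda-\Lambda .
$$
Let $\mathfrak j$ be the ideal generated by $t$ and all $\theta(t)$ with
$\theta\in T_{U_0}$. In the Grothendieck group,
$$
[\sT]-[\sV]=[T_{U_0}]-[\pi_0^*T_B]+[\calO_{U_0}/\mathfrak j].
$$
The class $[T_{U_0}]-[\pi_0^*T_B]$ has rank $1$ and first Chern class
$-K_0$, and its second Chern class pushes forward to $\nu$. It
contributes $\lambda+\kappa-\nu$ to $\xi$. Over $D$ the ideal $\mathfrak
j$ has finite colength in $\calO(-Z_D)$, so that
$$
\chi(\calO/\mathfrak j)\geq\chi(\calO_{Z_D})
=-\tfrac12Z_D\cdot(Z_D+K_0)\geq-\tfrac12\nu_D .
$$
By Lemma \ref{small classes} we get
$\xi\succeq-\frac32\nu\succeq-20\gamma b$, as well as
$3\lambda\preceq3\gamma b$ and $\Delta_0\preceq15\gamma b$. Substituting
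in \eqref{first bound} proves the proposition.
\end{proof}

\section{Modifications along fibers}
Let $\sE$ be $f^*T$ or $f^*W$. Let $r$ be its rank and write
$c_1(\sE)=r\mu H$. For a bundle of rank $r$ we put
$\dis=c_1^2/(2r)-\ch_2$. Then
$$
\pi_*\dis(f^*T)=\tfrac83h,\qquad\pi_*\dis(f^*W)=\tfrac58h .
$$

\subsection{A Bogomolov inequality}

\begin{defn}
A \textit{vertical quotient} of $\sE$ at $D$ is a quotient $\sQ$ of
$\sE|_{U_R}$ that is supported on the closed fiber and has locally free
kernel. Let $Y$ be its support, counted with multiplicities. The
\textit{gain} of $\sQ$ is
$$
G(\sQ)=-\chi(\sQ)-\frac12K\cdot Y+\mu H\cdot Y-\frac{Y^2}{2r}.
$$
\end{defn}

\begin{prop}\label{bogomolov}
Let $\sQ_D$ be vertical quotients of $\sE$ with supports $Y_D$, all but
finitely many of them zero. Then
$$
\sum G(\sQ_D)D\preceq\pi_*\dis(\sE)
+384\gamma\Bigl(h+b+\beta+\sum(H\cdot Y_D)D\Bigr).
$$
\end{prop}

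\begin{proof}
The kernels define a locally free subsheaf $\sE'\subset\sE$. Put
$Y=\sum Y_D$. Riemann--Roch gives $\ch_2(\sQ_D)=\chi(\sQ_D)+\frac12K\cdot
Y_D$, and so
$$
\pi_*\dis(\sE')=\pi_*\dis(\sE)-\sum G(\sQ_D)D .
$$
Let $\sG=\mathscr{E}nd(\sE')$. By Cramer's rule $\sE(-Y)\subset\sE'$,
so $\sG\subset\mathscr{E}nd(\sE)(Y)$. By convention 4, the latter lies
in a sum of copies of $\calO(3H+Y)$.

A bundle on a curve with $\mu_{\max}\geq0$ has at most
$\rk\cdot(\mu_{\max}+1)$ independent sections. So by Proposition
\ref{slopes}, both $\pi_*\sG$ and $\pi_*(\sG(K))$ have rank at most
$32r^2g$. The bundle $\sG$ is self-dual and
$\ch_2(\sG)=-2r\dis(\sE')$. From \eqref{grr}, \eqref{duality} and Lemma
\ref{norm} we get
$$
-2r\,\pi_*\dis(\sE')+r^2\lambda\preceq
32r^2\gamma\bigl(6h+2\pi_*(H\cdot Y)+b+\beta\bigr).
$$
The classes $\lambda$, $h$, $b$, $\beta$ and $\pi_*(H\cdot Y)$ are
pseudo-effective, and $r\leq4$. The proposition follows.
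\end{proof}

\subsection{Quotients on exceptional curves}

\begin{lem}\label{gain W}
For every $D$ there is a vertical quotient of $f^*W$ with $H\cdot
Y\leq2\beta_D$ and
$$
G\geq\tfrac38\,\#\{j:k_j=1\}+\tfrac12\,\#\{j:k_j=2\}.
$$
It is zero if $\delta_D=0$.
\end{lem}

\begin{proof}
Perform the blow-ups with $k_j\geq3$ first, and let $\sigma$ be the
composite of the remaining ones. The sheaf $\sigma_*f^*W$ is the kernel
of a map from $\calO^5$ to a torsion free sheaf on a regular surface, so
it is locally free. Let $\sQ$ be the cokernel of
$\sigma^*\sigma_*f^*W\to f^*W$. Then $\sigma_*\sQ=0$, and hence
$\chi(\sQ)\leq0$. Comparing determinants, we find
$Y=\sum_{k_j\leq2}k_jE_j$. Therefore $H\cdot Y=\sum_{k_j\leq2}k_j^2$ and
$$
G\geq\sum_{k_j\leq2}\Bigl(\frac{k_j}2-\frac{k_j^2}4+\frac{k_j^2}8\Bigr).
\qedhere
$$
\end{proof}

\begin{lem}\label{gain line}
Suppose that $\delta_D>0$ and that all $k_j$ equal $1$. Then $f^*T$ has
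a vertical quotient with $G\geq4/3$ and $H\cdot Y-Y^2\leq20\beta_D$.
\end{lem}

\begin{proof}
Let $\Gamma\subset U_R$ be the last exceptional curve. It is a
projective line over an extension of $\C(D)$ of some degree
$n\leq\beta_D$, and $f$ maps it isomorphically to a line. Let $\sE_1$ be
the kernel of the map from $f^*T$ onto the normal bundle of this line,
which has rank $2$ and degree $0$. Then $\sE_1|_\Gamma$ has rank $3$ and
degree $4$, so it has a quotient bundle of rank $2$ and degree at most
$2$. Let $\sE_2\subset\sE_1$ be the kernel, and put $\sQ=f^*T/\sE_2$.
Then $Y=4\Gamma$ and $\chi(\sQ)\leq6n$. So $H\cdot Y-Y^2=20n$ and
$$
G\geq n\bigl(-6+2+\tfrac83+\tfrac83\bigr)=\tfrac43n.\qedhere
$$
\end{proof}

\subsection{The quotient defined by the obstructions}
An effective divisor $Y$ supported on $F$ can be written as
$$
Y=\rho^*Y_0+\sum y_jE_j,\qquad Y_0=\rho_*Y,\quad y_j\in\mathbb{Z}.
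$$
Then
\begin{equation}\label{vertical}
-Y^2=-Y_0^2+\sum y_j^2,\qquad K\cdot Y=K_0\cdot Y-\sum y_j .
\end{equation}
Since $Y_0^2\leq0$ and $y_j^2+y_j\geq0$, it follows that
\begin{equation}\label{chi bound}
\chi(\calO_Y)=-\tfrac12Y\cdot(Y+K)\geq-\tfrac12K_0\cdot Y .
\end{equation}
Let $m(Y)$ be the largest integer $m$ with $\rho^*Y_0\geq mF$. Put
$\epsilon_D=1$ if $D\subset\Delta_0$, and $\epsilon_D=0$ otherwise.

\begin{lem}\label{obstruction}
Suppose that $\ell_D>0$. Then $f^*T$ has a vertical quotient $\sQ$ with
the following properties.\\
(a) $-\chi(\sQ)\leq H\cdot Y+\frac12K_0\cdot Y$.\\
(b) $\ell_D\leq-\chi(\sQ)+2K_0\cdot Y+m(Y)+3\epsilon_D$.\\
(c) If all $k_j$ equal $1$, then $m(Y)+\epsilon_D\geq1$.
\end{lem}

\begin{proof}
Let $A=\mathrm{H}^1(U_R,f^*T)$ and $\omega=\calO(K)$. By duality, the
identity of $A$ corresponds to a map $f^*T\to\omega\otimes_RA$. Let
$\sQ$ be its image. It is pure of dimension one, so the kernel is
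locally free. The identity of $A$ factors through $\mathrm{H}^1(\sQ)$,
and thus
\begin{equation}\label{h1}
\ell_D\leq h^1(\sQ)=-\chi(\sQ)+h^0(\sQ).
\end{equation}

(a) Since $T(1)$ is globally generated, so is $\sQ(H)$. Adding one
generator at a time, we filter it with quotients that are structure
sheaves of subschemes. The divisorial parts of these subschemes add up
to $Y$. By \eqref{chi bound} we get
$\chi(\sQ)+H\cdot Y\geq-\frac12K_0\cdot Y$.

(b) We have to bound $h^0(\sQ)$. First let $g\geq2$. A composition
series of $A$ gives a filtration of $\sQ$ whose quotients $\sQ_i$ are
subsheaves of $\omega|_F$. Let $Y_i\leq F$ be the support of $\sQ_i$,
with multiplicities. Then $\sQ_i$ embeds in the dualizing sheaf of
$Y_i$, so $h^0(\sQ_i)\leq h^1(\calO_{Y_i})$. On a relatively minimal
fibration of genus at least $2$, the bundle $\calO(2K_0)$ is relatively
globally generated \cite{lee}, and it has no $\mathrm{H}^1$. A general
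section gives an injection $\calO_{Y_i}\to\calO_{Y_i}(2K_0)$ with
cokernel of length $2K_0\cdot Y_i$. So $h^1(\calO_{Y_i})\leq2K_0\cdot
Y_i$, and summing gives $h^0(\sQ)\leq2K_0\cdot Y$.

Now let $g=1$, and let $\eta$ generate $\mathrm{H}^0(\omega)$. As
$\mathrm{H}^1(\omega)$ is free, we have $\mathrm{H}^0(\sQ)=\eta\otimes
A'$ for a submodule $A'\cong\bigoplus_{i=1}^sR/t^{a_i}$ of $A$, with all
$a_i\geq1$. Consider a component of $F$ that is not exceptional for
$\rho$. Let $n$ be its multiplicity and $o$ the order of $\eta$ along
it. By the canonical bundle formula $o<n$, and $o=0$ if $\epsilon_D=0$.
The stalk of $\sQ$ at its generic point contains a direct sum of cyclic
modules of lengths $na_i-o>0$. This stalk has three generators over a
discrete valuation ring, so $s\leq3$. The coefficient of the component
in $Y$ is therefore at least $n(\sum a_i-3\epsilon_D)$. This holds for
all such components, and so $h^0(\sQ)=\sum a_i\leq m(Y)+3\epsilon_D$.

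(c) If all $k_j$ equal $1$, then $\calO(-H)\cong\omega$ locally over
$U_0$, so $R^1\rho_*\calO(-H)=0$. Since $\sQ$ is a quotient of a sum of
copies of $\calO(-H)$, we get $R^1\rho_*\sQ=0$. If $Y$ were exceptional,
this would give $h^1(\sQ)=0$, against \eqref{h1}. So $Y_0\neq0$. When
$\epsilon_D=0$ the fiber of $\pi_0$ is smooth, and hence $m(Y)\geq1$.
\end{proof}

\section{Hilbert schemes of general type}
We keep the notations of the previous three sections.

\begin{thm}\label{main theorem}
If $e\geq10^9g$, then $K_B\succeq h/2000$. In particular $B$ is of
general type.
\end{thm}

\begin{proof}
For each $D$ choose a vertical quotient of $f^*T$ as follows.
\begin{itemize}
\item[(I)] If $\ell_D>0$, take the one from Lemma \ref{obstruction}.
\item[(II)] If $\ell_D=0$, $\delta_D>0$ and all $k_j$ equal $1$, take
the one from Lemma \ref{gain line}.
\item[(III)] Otherwise take zero.
\end{itemize}
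Let $Y_D$ be its support and $G_D$ its gain. Define the non-negative
numbers
$$
u_D=H\cdot Y_D,\qquad v_D=K_0\cdot Y_D,\qquad w_D=-Y_D^2,\qquad
m_D=m(Y_D).
$$
Let $u=\sum u_DD$, and define the divisors $v$, $w$ and $m$ in the same
way. All errors will be measured against the pseudo-effective class
$$
\Xi=h+b+\beta+u+w .
$$

\textit{Step 1: $v$ and $m$ are small.} Put $L=K_0-\frac{2g-2}eH$ and
$Y=\sum Y_D$. By Lemma \ref{small classes},
$$
-\pi_*(L^2)\preceq-\kappa+4\gamma b\preceq5\gamma b .
$$
Corollary \ref{hodge} for $L+\sqrt\gamma\,Y$ gives
$2\sqrt\gamma\,\pi_*(L\cdot Y)\preceq5\gamma b+\gamma w$. Since
$v=\pi_*(L\cdot Y)+\frac{2g-2}eu$, we obtain
\begin{equation}\label{v small}
v\preceq3\sqrt\gamma\,\Xi .
\end{equation}
Next, $\sum k_j^2\leq e\beta_D$ and $\sum y_j^2\leq w_D$, so that
$$
e\,m_D\leq H\cdot\rho^*\rho_*Y_D=u_D-\sum k_jy_j\leq
u_D+\sqrt{e\beta_Dw_D}.
$$
As $1/e\leq\gamma$, this gives
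\begin{equation}\label{m small}
m\preceq\sqrt\gamma\,\Xi .
\end{equation}

\textit{Step 2: the global inequality.} Let $G'_D$ be the gain of the
quotient of $f^*W$ from Lemma \ref{gain W}. Put
$$
x=\frac{121}{200},\qquad x'=\frac35,\qquad\text{so that}\qquad
2-\frac83x-\frac58x'=\frac7{600}.
$$
Proposition \ref{bogomolov} gives
$$
\sum G_DD\preceq\tfrac83h+384\gamma\,\Xi,\qquad
\sum G'_DD\preceq\tfrac58h+3\cdot384\gamma\,\Xi .
$$
Combine these, with weights $x$ and $x'$, with Proposition
\ref{canonical}. We get
\begin{equation}\label{global}
K_B\succeq\frac7{600}h+b+\sum c_DD-1000\gamma\,\Xi,
\end{equation}
where
$$
c_D=\beta_D-\delta_D-\iota_D+x'G'_D+xG_D-\ell_D .
$$
Here $\iota_D=1$ if $\delta_D>0$, and $\iota_D=0$ otherwise.

\textit{Step 3: the local inequality.} We claim that
\begin{equation}\label{local}
c_D\geq\frac{\beta_D+u_D+w_D}{1050}-\frac52v_D-2m_D-4\epsilon_D .
\end{equation}
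By Lemma \ref{gain W},
$$
\beta_D-\delta_D+x'G'_D-\tfrac x3\delta_D\geq\sum s(k_j),
$$
where
$$
s(1)=\tfrac38x'-\tfrac x3,\qquad s(2)=1+\tfrac12x'-\tfrac x3,\qquad
s(k)=k-1-\tfrac x3\quad(k\geq3).
$$
We have $s(1)=7/300\geq1/50$, and $s(k)\geq1+k/50$ for all $k\geq2$.

In case (III), either $\delta_D=0$ or some $k_j$ is at least $2$. So
$c_D\geq\beta_D/50$, while $u_D=w_D=0$.

In case (II) we have $\beta_D=\delta_D\geq1$ and
$$
c_D\geq\tfrac9{40}\beta_D-1+\tfrac43x\geq\tfrac1{50}\beta_D .
$$
This proves \eqref{local}, since $u_D+w_D\leq20\beta_D$.

In case (I), put $q=-Y_0^2+\sum(y_j+1)(y_j+2)\geq0$. By
\eqref{vertical},
$$
G_D=-\chi(\sQ)+\tfrac23u_D-\tfrac12v_D+\tfrac16q-\tfrac13\delta_D .
$$
Use part (b) and then part (a) of Lemma \ref{obstruction}. Since $x<1$
and $\frac53x-1=\frac1{120}$, we find
$$
xG_D-\ell_D\geq\frac{u_D}{120}+\frac q{10}-\frac x3\delta_D
-\frac52v_D-m_D-3\epsilon_D .
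$$
Moreover
$$
\sum s(k_j)-\iota_D\geq\tfrac1{50}\beta_D-m_D-\epsilon_D .
$$
This follows from the bounds on $s(k)$ if $\delta_D=0$ or if some
$k_j\geq2$. In the remaining case it follows from Lemma
\ref{obstruction}(c). Hence
$$
c_D\geq\frac{\beta_D}{50}+\frac{u_D}{120}+\frac q{10}
-\frac52v_D-2m_D-4\epsilon_D .
$$
Every integer $y$ satisfies $y^2\leq4+3(y+1)(y+2)$, so
$w_D\leq4\beta_D+3q$. This proves \eqref{local} in case (I) as well.

\textit{Step 4: conclusion.} Substitute \eqref{local} in \eqref{global},
and use \eqref{v small}, \eqref{m small} and $\Delta_0\preceq15\gamma
b$. The result is
$$
K_B\succeq\Bigl(\frac1{1050}-10\sqrt\gamma-1060\gamma\Bigr)\Xi .
$$
For $\gamma\leq10^{-9}$ the coefficient exceeds $1/2000$. Since
$\Xi\succeq h$ and $h$ is big, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro main}]
The Hilbert scheme is not empty by Lemma \ref{nonempty}. A general curve
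$C$ of any component has $\mathrm{H}^1(T|_C)=0$ by Proposition
\ref{slopes}. So $\mathrm{H}^1(N)=0$, and the map
$\mathrm{H}^0(N)\to\mathrm{H}^1(T_C)$ is surjective. The component is
therefore generically smooth of dimension $2e$ and dominates the moduli
space of curves. It is of general type by Theorem \ref{main theorem}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro cor}]
The components of a general fiber of a rational map from a variety of
general type are of general type. For (a), apply this to the
Abel--Jacobi map, whose target has dimension $5<2e$. For (b), apply it
to the map from each component to the moduli space of curves. The space
of embeddings of a general $C$ is a finite cover of the fiber of
$\calH^{e,g}(X)$ over $[C]$, and a finite cover of a variety of general
type is of general type.
\end{proof}

\end{document}
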